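\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\counterwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\D}{\mathcal D}
\newcommand{\gen}{\mathfrak g}
\newcommand{\dd}{d^\dagger}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Id}{\operatorname{Id}}

\title{Rank one geometry of surface homeomorphism groups\\ and the fine curve graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

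\begin{abstract}
Let $S$ be a closed orientable hyperbolic surface. We show that three properties of a quasi-geodesic in the group $\Homeo_0(S)$ coincide:
\begin{itemize}
\item it is Morse;
\item it is strongly contracting for the displacement metric;
\item its image in the fine curve graph is a quasi-geodesic.
\end{itemize}
Thus the homeomorphisms acting hyperbolically on the fine curve graph are the rank one elements of $\Homeo_0(S)$, and the stable subgroups are those that embed quasi-isometrically in this graph.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $S$ is a closed oriented surface of genus $\gen\ge2$ with a hyperbolic metric, $\Hy$ is its universal cover, and $\Gamma$ is the deck group. We write $G=\Homeo_0(S)$ for the group of homeomorphisms isotopic to the identity.

\begin{definition}
A \emph{curve} is a non-contractible simple closed curve in $S$, not taken up to isotopy. The \emph{fine curve graph} $C^\dagger(S)$ has the curves as vertices, two of them being adjacent when they are disjoint. Its path metric is denoted by $\dd$.
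\end{definition}

Bowden, Hensel and Webb \cite{BHW} introduced this graph and showed that it is connected and Gromov hyperbolic. A homeomorphism $f$ \emph{acts hyperbolically} on it when $\dd(c,f^nc)$ grows linearly for a curve $c$. Following the torus case \cite{BHMMW}, Guih\'eneuf and Militon described these homeomorphisms in dynamical terms.

\begin{theorem}[\cite{GM}]\label{GM}
For $f\in G$, the following conditions are equivalent:
\begin{itemize}
\item $f$ acts hyperbolically on $C^\dagger(S)$;
\item the ergodic homological rotation set of $f$ has nonempty interior;
\item $f$ is isotopic to a pseudo-Anosov map relative to a finite invariant set.
\end{itemize}
\end{theorem}

In the mapping class group, the curve graph does more than recognise pseudo-Anosov elements. It detects exactly the directions in which the group itself is negatively curved \cite{Be,DT,ABD}. The purpose of this paper is to prove the same for $G$ and $C^\dagger(S)$.

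The group $G$ has a natural geometry. Each $f\in G$ has a unique lift commuting with $\Gamma$, and this identifies $G$ with the group of homeomorphisms of $\Hy$ commuting with $\Gamma$. The \emph{displacement metric} is the right-invariant metric
\[d(f,g)=\max_{x\in\Hy}d_\Hy(fx,gx),\qquad \|f\|=d(f,\Id).\]
By Militon \cite{Mi}, it is quasi-isometric to the fragmentation metric. By Mann and Rosendal \cite{MR}, it therefore represents the canonical quasi-isometry type of the topological group $G$. They also show that $G$ contains a quasi-isometric copy of the Banach space $C([0,1])$.

A \emph{$\lambda$-quasi-geodesic} is a map $\gamma$, defined on an interval of $\R$ or $\Z$ and not necessarily continuous, such that $|s-t|/\lambda-\lambda\le d(\gamma(s),\gamma(t))\le\lambda|s-t|+\lambda$.

\begin{definition}
Let $A=(g_n)$ be a quasi-geodesic of $G$ indexed by an interval of $\Z$.
\begin{itemize}
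\item $A$ is \emph{Morse} if there is a function $M$ such that every $\mu$-quasi-geodesic with endpoints in $A$ stays within $M(\mu)$ of $A$.
\item $A$ is \emph{strongly contracting} if there is $B>0$ with the following property. Whenever $p,p'\in A$ are nearest points to $g,g'\in G$ and $d(p,p')\ge B$, we have
\begin{equation}\label{contr}
d(g,g')\ge d(g,p)+d(p,p')+d(p',g')-B.
\end{equation}
\end{itemize}
\end{definition}

The second property implies its more familiar form: balls disjoint from $A$ have uniformly bounded projections to $A$. The first is a quasi-isometry invariant, so it can be read in the fragmentation metric.

Fix a nonseparating simple closed geodesic $\alpha$ and set $\Phi(g)=g^{-1}(\alpha)\in C^\dagger(S)$.

\begin{thm}\label{main}
Let $A=(g_n)$ be a finite or infinite $\lambda$-quasi-geodesic of $\Homeo_0(S)$. The following conditions are equivalent:
\begin{enumerate}
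\item $A$ is Morse.
\item $A$ is strongly contracting.
\item The sequence $(\Phi(g_n))$ is a quasi-geodesic of $C^\dagger(S)$.
\end{enumerate}
The constants in each condition are controlled by $S$, $\lambda$ and the constants in any other one.
\end{thm}

For the powers of one homeomorphism, this adds to Theorem~\ref{GM} two conditions that involve neither curves nor homology.

\begin{cor}\label{elements}
The conditions of Theorem~\ref{GM} hold if and only if $(f^n)_{n\in\Z}$ is a Morse quasi-geodesic, and if and only if it is a strongly contracting quasi-geodesic. In that case there are $v,c>0$ such that, for all $n\ge0$ and $h\in G$,
\[nv\le\|f^n\|\le nv+c\qquad\text{and}\qquad d(h,\langle f\rangle)\le c\,\|hfh^{-1}\|.\]
\end{cor}

The first estimate bounds the deviations from the maximal speed in the universal cover. The second says that a conjugacy keeps $f$ in a bounded set only if it is boundedly close to a power of $f$.

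Following \cite{DT}, call a finitely generated subgroup of $G$ \emph{stable} if the geodesics of its right-invariant word metric are Morse quasi-geodesics of $G$, with uniform constants.

\begin{cor}\label{groups}
\begin{enumerate}
\item A finitely generated subgroup of $G$ is stable if and only if its orbit map to $C^\dagger(S)$ is a quasi-isometric embedding.
\item The group $G$ has the Morse local-to-global property of \cite{RST}. That is, given $\lambda$ and $M$, there is $L$ such that a sequence in which any $L$ consecutive terms form an $M$-Morse $\lambda$-quasi-geodesic is a Morse quasi-geodesic, with uniform constants.
\end{enumerate}
\end{cor}

\begin{example}
The paper \cite{GM} gives a homeomorphism in genus $2$ whose full homological rotation set has nonempty interior, but which does not act hyperbolically. Its displacement grows linearly, so its powers form a quasi-geodesic. By Corollary~\ref{elements}, this quasi-geodesic is not Morse.
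\end{example}

For mapping class groups, the equivalence of \textit{1.} and \textit{3.} rests on the Masur--Minsky hierarchies. Condition \textit{2.} depends on the metric. It can fail for a pseudo-Anosov axis in a Cayley graph \cite{RV}, and it holds in the injective model of Haettel, Hoda and Petyt \cite{HHP}, by Sisto and Zalloum \cite{SZ}. For homeomorphisms, the closest earlier results are the metric forms of weak proper discontinuity proved by Choi \cite{Ch} for pseudo-Anosov maps, and by Hensel and Le Roux \cite{HL} on the torus. We use no hierarchy. We do not treat the torus or the other components of $\Homeo(S)$, and our constants are not explicit.

\subsection*{Plan of the proof}

We prove $\textit{1.}\Rightarrow\textit{2.}\Rightarrow\textit{3.}\Rightarrow\textit{1.}$

Section~\ref{tripods} is preparatory. It shows that $G$ has geodesics and tripods up to a fixed additive error. We give a full proof, as we know of no published reference.

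The implication $\textit{1.}\Rightarrow\textit{2.}$ (Section~\ref{sec12}) adapts the use of tripods in \cite{SZ}.

For $\textit{2.}\Rightarrow\textit{3.}$ (Section~\ref{sec23}), we attach to each curve a ray in $G$. Disjoint curves give rays spanning a flat, and these rays have nearly the same projection to $A$. The route from Morse to contracting to hyperbolic is also the one taken by Calvez and Wiest \cite{CW} for Garside groups.

The implication $\textit{3.}\Rightarrow\textit{1.}$ (Section~\ref{sec31}) rests on a weak form of acylindricity, obtained by studying the curves that avoid a long arc. From there we argue as Sisto does in \cite{Si}.

The corollaries are deduced in Section~\ref{seccor}.

\section{Geodesics and tripods for the displacement metric}\label{tripods}

We use three classical facts.
\begin{itemize}
\item[(F1)] Consider non-contractible simple loops based at a point of $S$ and meeting only there. They fall into at most $6\gen-3$ homotopy classes up to inversion. Two homotopic ones bound a bigon whose interior is embedded and misses both loops (see \cite{Ep}).
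\item[(F2)] Let two disjoint compact subsets of a closed disc meet its boundary in two arcs, possibly reduced to points. Then the two remaining boundary arcs are joined by a path avoiding both sets. Indeed, take a regular level of a smooth function separating the two sets. It has an odd number of endpoints on each remaining arc.
\item[(F3)] Janiszewski's theorem: if two closed subsets of the sphere have connected intersection and neither separates $x$ from $y$, then their union does not separate $x$ from $y$.
\end{itemize}

Fix $o\in\Hy$ and a finite generating set $\Sigma$ of $\Gamma$. Let $\mathcal M$ be the space of all continuous maps $\Hy\to\Hy$ commuting with $\Gamma$, with the metric $d$ given by the same formula as on $G$.

\begin{proposition}\label{retract}
There are a constant $C$ and a map $\sigma:\mathcal M\to G$, equal to the identity on $G$, such that $d(\sigma\varphi,\sigma\psi)\le d(\varphi,\psi)+C$ for all $\varphi,\psi\in\mathcal M$.
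\end{proposition}

The homeomorphism $\sigma\varphi$ will come from the next lemma. Its task is to extract an embedded graph from overlapping connected sets, as is done for string graphs in \cite{Da}.

\begin{lemma}\label{spine}
For every $K$ there is $C$ with the following property. Let $V\subset\Hy$ be a connected open set containing a point $x$ and the points $sx$, $s\in\Sigma$. Suppose that $\eta V\cap V=\emptyset$ whenever $\eta\in\Gamma$ and $d_\Hy(o,\eta o)>K$. Then there is $h\in G$ such that, for every $y\in\Hy$, every unbounded connected set containing $y$ meets a translate $\eta V$ with $d_\Hy(hy,\eta o)\le C$.
\end{lemma}

\begin{proof}
Here \emph{bounded} numbers are bounded in terms of $S$ and $K$. Put $V_n=\bigcup_{d_\Hy(o,\eta o)\le n}\eta V$. Call a set \emph{small} if it lies in a translate of $V_n$ with $n$ bounded. If $\eta V_n$ meets $V_n$, then $d_\Hy(o,\eta o)\le2n+K$. So a connected union of boundedly many small sets is small.

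We build connected piecewise smooth graphs $\Theta_0\subset\Theta_1\subset\cdots$ in $S$, starting from the projection $\Theta_0$ of $x$. The graph $\Theta_k$ has first Betti number $k$ and boundedly many edges, all with small lifts. The stabiliser $\Gamma_k$ of the component through $x$ of its preimage increases strictly with $k$. Collapsing a spanning tree and applying (F1), we see that $k\le6\gen-3$. So the bounds deteriorate only a bounded number of times.

Suppose that $\Gamma_k\ne\Gamma$. Let $\tilde N$ be the preimage of a thin regular neighbourhood of $\Theta_k$. For some $s\in\Sigma$, the points $x$ and $sx$ lie in different components of $\tilde N$. Hence $V$ contains a smooth arc $e$ that crosses the closure $W$ of a component of $\Hy\setminus\tilde N$, from a boundary curve $L$ to another one. Each boundary curve separates $\Hy$, so distinct boundary curves of $W$ lie on distinct components of $\tilde N$.

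\medskip
\emph{We first make $e$ disjoint from its translates by the stabiliser of $L$.} There is something to do only if this stabiliser is an infinite cyclic group $\langle\zeta\rangle$ and $\zeta^jV$ meets $V$ for some $j\neq0$. Then $d_\Hy(o,\zeta o)\le K$, and there is a bounded $J$ such that $\zeta^jV\cap V=\emptyset$ for $|j|>J$. All components of $\tilde N$ are unbounded in this case, so $W$ is simply connected and $e$ separates it.

Let $E\subset V$ be a thin band around $e$ in $W$. Choose a smooth $u:W\to[0,1]$ equal to $0$ on the side of $E$ containing the repelling end of $L$, and to $1$ on the other side. The sum
\[t=\sum_{j\ge0}u\circ\zeta^{-j}-\sum_{j<0}(1-u\circ\zeta^{-j})\]
is locally finite and satisfies $t\circ\zeta=t+1$. It takes integer values outside $\bigcup_i\zeta^iE$, and $|t-i|\le J+1$ on $\zeta^iE$. A regular level $t=\theta\in(0,1)$ is therefore a compact $1$-manifold contained in $\bigcup_{|i|\le J+2}\zeta^iE$, and it is disjoint from its other $\langle\zeta\rangle$-translates. It has an odd number of endpoints on $L$. One of its components thus joins $L$ to another boundary curve, and we take this small arc as the new $e$.

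\medskip
\emph{We now enlarge the graph.} Follow $e$ from $L$ until it ends, or until it first hits a translate, by some $\eta\ne1$, of the part already traversed. In the second case $\eta$ preserves $W$ and does not preserve $L$. The traversed part projects to an embedded arc, or to an embedded arc ending in a loop. Join its endpoints on the boundary of the neighbourhood to $\Theta_k$ by short arcs. This gives $\Theta_{k+1}$. Its preimage connects the component of $\tilde N$ containing $L$ to another one, so $\Gamma_{k+1}\supsetneq\Gamma_k$.

\medskip
The construction ends with a graph $\Theta$ whose preimage $\tilde\Theta$ is connected, so that the faces of $\Theta$ are discs. Lift a spanning tree through $x$. The lift lies in $V_n$ for a bounded $n$. Label each other edge by the element $\eta$ such that a lift of the edge joins this tree to its $\eta$-translate. Then $d_\Hy(o,\eta o)$ is bounded.

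There are thus finitely many possible labelled combinatorial types of the cell decomposition. Two graphs of the same type differ by a homeomorphism that commutes with $\Gamma$ and matches the lifted trees. Fix one model for each type that occurs, and let $h\in G$ send $\tilde\Theta$ to its model.

An unbounded connected set containing $y$ meets $\tilde\Theta$ at a point $y'$ that lies in a common closed face with $y$. Since there are finitely many models, $d_\Hy(hy,hy')$ is bounded, and $y'$ lies in some $\eta V$ with $d_\Hy(hy',\eta o)$ bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{retract}]
Every $\varphi\in\mathcal M$ extends continuously to the closed disc $\overline\Hy$ by the identity on $\partial\Hy$. A \emph{half-plane} is a component of the complement in $\overline\Hy$ of a complete geodesic and its endpoints.

For a half-plane $P$, let $U(P)=U_\varphi(P)$ be the component of $\varphi^{-1}(P)$ containing the arc $P\cap\partial\Hy$. This set increases with $P$ and is $\Gamma$-equivariant, and $U(P)\cap\Hy$ is connected and unbounded.

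Say that $P$ and $Q$ \emph{overlap} if their complements are disjoint. The strip $P\cap Q$ then has two ideal arcs. Applying (F2) to the preimages of the two complements gives:
\begin{equation}\label{cross}
U(P)\cap U(Q)\text{ contains a path joining the two ideal arcs of }P\cap Q.
\end{equation}
The constants below depend only on $S$.

\medskip
\emph{Step 1: a base point.} Take two thin strips $Q_1\cap Q_3$ and $Q_2\cap Q_4$ around perpendicular geodesics through $o$, so that their ideal arcs alternate. The two paths given by \eqref{cross} meet at a point $x\in\Hy$, which lies in all four sets $U(Q_i)$. For $R_0$ large, every half-plane $Q$ containing the ball $B(o,R_0)$ contains some $Q_i$, so that $x\in U(Q)$. By equivariance there is $R_1$ such that $U(Q)$ contains $x$ and all $sx$, $s\in\Sigma$, whenever $Q\supset B(o,R_1)$.

\medskip
\emph{Step 2: a connected set.} Cover $\partial\Hy$ by half-planes $E_1,\dots,E_m$ in cyclic order, with only consecutive closures meeting. Take them so small that any three consecutive closures miss some half-plane containing $B(o,R_1)$.

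Let $F_i$ be the closure of $U(E_i)$, and let $Y$ be the closed exterior of the disc $\overline\Hy$ in the sphere. Each $F_i$ is connected, meets $Y$, and meets no other $F_j$ except its two neighbours. By Step 1, the union of $Y$ with three consecutive $F_i$ does not separate $x$ from $sx$.

We claim, by induction on $k$, that neither does $Y\cup F_1\cup\dots\cup F_k$. To add $F_{k+1}$, let $Y'$ be the union of $Y$ with the neighbours of $F_{k+1}$ of index at most $k$. Apply (F3) to the previous union and to $Y'\cup F_{k+1}$. Their intersection is the connected set $Y'$.

So the component $V$ of $\Hy\setminus\bigcup_iF_i$ containing $x$ contains every $sx$. There is $R_2>R_0$ such that each half-plane at distance at least $R_2$ from $o$ lies in some $E_i$. Hence, for every $\eta\in\Gamma$,
\begin{equation}\label{avoid}
\eta V\cap U(P)=\emptyset\quad\text{if }d_\Hy(\eta o,P)\ge R_2.
\end{equation}

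\medskip
\emph{Step 3: far translates of $V$ are disjoint.} If $d_\Hy(o,\eta o)$ is large, there are overlapping half-planes $P,Q$ with $d_\Hy(o,P)\ge R_2$ and $d_\Hy(\eta o,Q)\ge R_2$. Let $P^*,Q^*$ be the opposite half-planes. Step 1 gives $x\in U(P^*)$ and $\eta x\in U(Q^*)$. If $V$ met $\eta V$, the set $U(P^*)\cup V\cup\eta V\cup U(Q^*)$ would be connected. It would join the ideal arcs of $P^*$ and $Q^*$ while avoiding the path \eqref{cross}, which separates them.

\medskip
\emph{Step 4: the map $\sigma$.} Lemma~\ref{spine} now applies to $V$. By \eqref{avoid}, the resulting $h\in G$ satisfies
\begin{equation}\label{straight}
d_\Hy(hy,P)\le C_0\quad\text{for every half-plane $P$ and every }y\in U_\varphi(P)\cap\Hy,
\end{equation}
for a uniform $C_0$. Put $\sigma\varphi=h$. If $\varphi\in G$, we take $h=\varphi$ instead, which also satisfies \eqref{straight}.

\medskip
\emph{Step 5: the estimate.} Let $h=\sigma\varphi$, $h'=\sigma\psi$ and $\delta=d(\varphi,\psi)$. Suppose that $D=d_\Hy(hy,h'y)>\delta+2C_0$ for some $y$. Parametrise by arclength the geodesic through $hy$ (at time $0$) and $h'y$ (at time $D$). Let $H_t^-$ and $H_t^+$ be the half-planes before and after its perpendicular at time $t$. Choose
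\[C_0<t_1<t_2,\qquad t_2+\delta<t_3<D-C_0.\]
By \eqref{cross}, a path $\ell$ in $U_\varphi(H^+_{t_1})\cap U_\varphi(H^-_{t_2})$ separates the two ends of the geodesic. Since $\psi$ maps $U_\varphi(H^-_{t_2})$ into $H^-_{t_3}$, this path also lies in $U_\psi(H^-_{t_3})$.

By \eqref{straight}, $h(\ell)$ avoids the ray $(-\infty,0]$ and $h'(\ell)$ avoids the ray $[D,+\infty)$. The preimages of these rays, under $h$ and $h'$ respectively, both start at $y$. Together they join the two ends of the geodesic and avoid $\ell$. This is a contradiction, so $d(h,h')\le\delta+2C_0$.
\end{proof}

We need only two consequences.

\begin{proposition}\label{helly}
There is $C=C(S)$ such that:
\begin{enumerate}
\item Any $f,g\in G$ are joined by a \emph{segment} $[f,g]$, that is, a map $\gamma:[0,d(f,g)]\to G$ from $f$ to $g$ with $\big|d(\gamma(s),\gamma(t))-|s-t|\big|\le C$.
\item If $f_1,f_2,f_3\in G$ and $r_1,r_2,r_3\ge0$ satisfy $d(f_i,f_j)\le r_i+r_j$ for all $i,j$, then some $h\in G$ satisfies $d(h,f_i)\le r_i+C$ for all $i$.
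\end{enumerate}
\end{proposition}

\begin{proof}
For 1., apply $\sigma$ to the pointwise geodesic interpolation between $f$ and $g$. The upper bound comes from Proposition~\ref{retract}, and the lower bound then follows from the triangle inequality.

For 2., let $\varphi(x)$ minimise the convex function $p\mapsto\max_i(d_\Hy(p,f_ix)-r_i)$. The minimiser is unique, because a distance function is not constant on any geodesic segment. Hence $\varphi\in\mathcal M$.

Suppose that the minimum $\rho$ is positive. The directions from $\varphi(x)$ to the points $f_ix$ realising the maximum do not lie in an open half-circle. Two of them therefore make an angle at least $2\pi/3$. The hyperbolic law of cosines gives $d_\Hy(f_ix,f_jx)\ge r_i+r_j+2\rho-1$, so $\rho\le1/2$. Thus $d(\varphi,f_i)\le r_i+1/2$, and $h=\sigma\varphi$ works.
\end{proof}

Finally, we record that $\Phi$ is coarsely Lipschitz. Let $\beta$ be a curve isotopic to $\alpha$. By \cite[Section 5]{GM}, $\dd(\alpha,\beta)$ is at most one more than the number of lifts of $\alpha$ met by a lift of $\beta$ in the infinite cyclic cover dual to $\alpha$. For $\beta=k(\alpha)$, this number is at most a constant times $\|k\|+1$. So, enlarging $C$,
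\begin{equation}\label{lip}
\dd(\Phi(g),\Phi(g'))\le C\,d(g,g')+C.
\end{equation}

\section{Morse quasi-geodesics are strongly contracting}\label{sec12}

Suppose that $A$ is $M$-Morse. In this section, $O(1)$ denotes quantities bounded in terms of $S$ and $M$.

\begin{lemma}\label{oneside}
If $p\in A$ is a nearest point to $g$, then $d(g,a)\ge d(g,p)+d(p,a)-O(1)$ for every $a\in A$.
\end{lemma}

\begin{proof}
Choose $r_g,r_p,r_a\ge0$ whose pairwise sums are the distances between $g$, $p$ and $a$. Let $c$ be given by Proposition~\ref{helly} for these radii. The concatenation of $[p,c]$ and $[c,a]$ is an $O(1)$-quasi-geodesic, so $d(c,A)=O(1)$. Hence $r_g+r_p=d(g,A)\le r_g+O(1)$, that is, $r_p=O(1)$. It remains to note that $d(g,a)=d(g,p)+d(p,a)-2r_p$.
\end{proof}

\begin{proof}[Proof of $\textit{1.}\Rightarrow\textit{2.}$]
Let $p,p'\in A$ be nearest points to $g,g'$. Put
\[\rho=d(g,p),\quad\rho'=d(g',p'),\quad D=d(p,p'),\quad\Delta=\rho+\rho'+D-d(g,g')\ge0,\]
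and let $t=\min(\Delta/2,D,\rho,\rho')$. We show that $t=O(1)$.

Two applications of Proposition~\ref{helly} give points $c$ and then $c'$ satisfying, up to $O(1)$,
\begin{align*}
d(c,p)&\le t,& d(c,g)&\le\rho-t,& d(c,g')&\le\rho'+D-t,\\
d(c',p')&\le t,& d(c',g')&\le\rho'-t,& d(c',c)&\le D.
\end{align*}
The pairwise conditions follow from the triangle inequality and from $2t\le\Delta$.

Let $x$ be the point of $[p,c]$ with parameter $s$. Then $d(g,x)\le\rho-s+O(1)$, and Lemma~\ref{oneside} gives
\begin{equation}\label{leg}
d(x,a)\ge s+d(p,a)-O(1)\qquad(a\in A).
\end{equation}
The same holds for the point $x'$ of $[p',c']$ with parameter $s'$. Hence $d(x,x')\ge D+s-s'-O(1)$, and symmetrically, so that $d(x,x')\ge D-O(1)$.

Consider the concatenation of $[p,c]$, $[c,c']$ and $[p',c']$ reversed. Its parameter interval has length at most $3D+O(1)$, so pairs of points on the two outer segments satisfy a uniform quasi-geodesic inequality. Now let $x\in[p,c]$ and $w\in[c,c']$ be at parameter distances $a$ and $b$ from $c$. Then $d(x,w)\ge a-b-O(1)$, and
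\[d(x,w)\ge d(x,c')-d(w,c')\ge b-O(1).\]
So $d(x,w)\ge(a+b)/3-O(1)$. The corner $c'$ is treated in the same way.

The concatenation is thus an $O(1)$-quasi-geodesic with endpoints in $A$. By \eqref{leg}, it reaches distance $t-O(1)$ from $A$. Hence $t=O(1)$.

Lemma~\ref{oneside} also gives $\Delta\le2\min(\rho,\rho')+O(1)$. Therefore $\Delta=O(1)$ as soon as $D$ exceeds the bound on $t$. This is \eqref{contr}.
\end{proof}

\section{Contracting quasi-geodesics make linear progress among curves}\label{sec23}

Suppose that the $\lambda$-quasi-geodesic $A=(g_n)$ satisfies \eqref{contr}. For each $y\in G$, choose a nearest point $\pi(y)\in A$. From \eqref{contr} we get
\begin{equation}\label{gate}
d(y,a)\ge d(y,A)+d(\pi(y),a)-B\qquad(a\in A),
\end{equation}
and
\begin{equation}\label{near}
d(y,y')<d(y,A)+d(y',A)\ \Longrightarrow\ d(\pi(y),\pi(y'))<B.
\end{equation}

\begin{lemma}\label{add}
For $i\le m\le j$, we have $d(g_i,g_j)\ge d(g_i,g_m)+d(g_m,g_j)-O(1)$, where $O(1)$ depends on $S$, $\lambda$ and $B$.
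\end{lemma}

\begin{proof}
Let $y\in[g_i,g_j]$. Adding the inequalities \eqref{gate} for $a=g_i$ and $a=g_j$ shows that $d(y,A)=O(1)$. As $y$ runs along the segment in unit steps, the index of $\pi(y)$ goes from about $i$ to about $j$ by bounded steps. So the segment passes within $O(1)$ of $g_m$.
\end{proof}

A \emph{$c$-flat} is a map $F:\R^2\to G$ such that $\big|d(F(u),F(u'))-|u-u'|_\infty\big|\le c$.

\begin{lemma}\label{flat}
Let $F$ be a $c$-flat with $d(F(0),A)\le c$. For all $T\ge0$, the distance from $\pi(F(T,0))$ to $F(0)$ is bounded in terms of $S$, $\lambda$, $B$ and $c$.
\end{lemma}

\begin{proof}
Here $O(1)$ may also depend on $c$. Put $g=\pi(F(0))$, $z=F(T,0)$, $p=\pi(z)$ and $D=d(g,p)$, and assume that $D$ is large. By \eqref{gate}, $T\ge D-O(1)$.

For $|t|\le D/4$, let $y=F(D/4,t)$ and $q=\pi(y)$. Then
\[d(g,y)=D/4+O(1),\qquad d(y,z)=T-D/4+O(1).\]
Moreover $d(g,q)\le2d(g,y)$, so $d(q,p)\ge D/2-O(1)\ge B$. By \eqref{gate} and \eqref{contr},
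\begin{align*}
T+O(1)=d(g,y)+d(y,z)&\ge d(g,q)+2d(y,A)+d(q,p)+d(p,z)-2B\\
&\ge2d(y,A)+d(g,z)-2B.
\end{align*}
Since $d(g,z)=T+O(1)$, we get $d(y,A)=O(1)$.

The values $t=0,\pm D/4$ thus give three points of $A$ at distance $D/4+O(1)$ from $g$, pairwise at distance at least $D/4-O(1)$. Two of them lie on the same side of $g$ along $A$. By Lemma~\ref{add}, these two are $O(1)$ apart. Hence $D=O(1)$.
\end{proof}

Flats are easy to find. Let $N\cong\R/\Z\times[0,1]$ be a non-contractible embedded annulus. A \emph{push} in $N$ is a homeomorphism $Q$ equal to the identity outside $N$ and to $(\theta,r)\mapsto(\theta+b(r),r)$ in $N$, where $b$ is continuous with values in $[0,1]$, $b(0)=b(1)=0$ and $b(1/2)=1$.

Such a $Q$ belongs to $G$. If $\ell$ is the length of the closed geodesic homotopic to the core of $N$, then $\|Q^n\|-|n|\ell$ is bounded. Write $Q_T=Q^{\lfloor T/\ell\rfloor}$. Two pushes $Q,Q'$ in disjoint annuli commute, and $\|Q^nQ'^m\|=\max(\|Q^n\|,\|Q'^m\|)$. So $(s,t)\mapsto Q_sQ'_t$ is a $c$-flat for some $c$, and so are its right translates.

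\begin{proof}[Proof of $\textit{2.}\Rightarrow\textit{3.}$]
First let $Q,Q'$ be any two pushes in disjoint annuli. By Lemma~\ref{flat}, the differences $d(Q_T,A)-T$ and $d(Q'_T,A)-T$ stay bounded as $T\to+\infty$. So does $d(Q_T,Q'_T)-T$. These bounds depend on $Q$, $Q'$ and $A$, but \eqref{near} turns them into a uniform one:
\begin{equation}\label{adjacent}
d(\pi(Q_T),\pi(Q'_T))<B\quad\text{for all large }T.
\end{equation}

Next fix, once and for all, a push $P$ in an annulus disjoint from $\alpha$, and a second push in an annulus disjoint from the first. For $g\in A$, apply Lemma~\ref{flat} to the right translate by $g$ of the flat they span. It gives $d(\pi(P_Tg),g)\le B'$, where $B'$ depends only on $S$, $\lambda$ and $B$. In particular $d(P_Tg,A)\to\infty$.

The conjugate $P^g=g^{-1}Pg$ is a push in an annulus disjoint from $\Phi(g)$, and $d(P^g_T,P_Tg)=\|g\|$ does not depend on $T$. So \eqref{near} gives
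\begin{equation}\label{ends}
d(\pi(P^g_T),g)\le B+B'\quad\text{for all large }T.
\end{equation}

Now let $\alpha_0,\dots,\alpha_k$ be a path in $C^\dagger(S)$ from $\Phi(g_i)$ to $\Phi(g_j)$. Choose pushes $Q^{(0)},\dots,Q^{(k)}$ in annuli around these curves. If the annuli are thin enough, consecutive terms of the sequence
\[P^{g_i},\ Q^{(0)},\ \dots,\ Q^{(k)},\ P^{g_j}\]
are pushes in disjoint annuli. For a single large $T$, the inequalities \eqref{adjacent} and \eqref{ends} add up to
\[d(g_i,g_j)\le(k+4)B+2B'.\]
Together with \eqref{lip}, this shows that $(\Phi(g_n))$ is a quasi-geodesic, with controlled constants.
\end{proof}

\section{Quasi-geodesics of the fine curve graph are Morse}\label{sec31}

For a compact set $X\subset S$, let $\D(X)$ be the subgraph of $C^\dagger(S)$ spanned by the curves disjoint from $X$. Such subgraphs, and their quasi-convexity, were used in \cite{BHW2}. The second item below is the key point: the curves avoiding a long arc cannot follow a bounded pair of homeomorphisms far in $C^\dagger(S)$.

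\begin{lemma}\label{arc}
There is $c=c(S)$ such that, for embedded arcs $X\subset S$:
\begin{enumerate}
\item $\D(X)$ is $c$-quasi-convex in $C^\dagger(S)$.
\item For every $K$ there is $R$ such that, if the lifts of $X$ have diameter at least $R$ and $\|k_1\|,\|k_2\|\le K$, then
\[\dd(\Phi(k_1),\Phi(k_2))\le c\,\big(\dd(\Phi(k_1),\D(X))+\dd(\Phi(k_2),\D(X))+1\big).\]
\end{enumerate}
\end{lemma}

\begin{proof}
The quotient $S/X$ is homeomorphic to $S$. Let $p$ be the image of $X$.

If a curve $\gamma$ meets $X$, a \emph{piece} of $\gamma$ is a component of $\gamma\setminus X$ whose lifts join two different lifts of $X$. Pieces exist. Indeed, a lift of $\gamma$ followed for one period from a point of a lift $\tilde X$ ends on another lift of $X$, so it contains a lifted piece starting on $\tilde X$. If $\gamma$ misses $X$, its only piece is $\gamma$ itself. In all cases the closure of a piece is a non-contractible simple loop in $S/X$.

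For a piece $s$, let $\mathcal O(s)$ be the set of curves of $\D(X)$ disjoint from $s$. It contains all close parallel copies of the loop, so it is nonempty and has diameter at most $2$ in $\D(X)$. If $s$ and $s'$ are disjoint, their loops meet at most at $p$. As $\gen\ge2$, a regular neighbourhood of the union of the loops then has a non-contractible boundary curve, so $\mathcal O(s)\cap\mathcal O(s')\ne\emptyset$.

Send each curve to an element of $\mathcal O(s)$, for one of its pieces $s$. However the choices are made, this map is $4$-Lipschitz from $C^\dagger(S)$ to the graph $\D(X)$, and it moves curves of $\D(X)$ to adjacent ones. Hence geodesics of $\D(X)$ are uniform quasi-geodesics of $C^\dagger(S)$, and 1.\ follows from hyperbolicity. It also follows that $\dd(\gamma,\gamma')\le5\dd(\gamma,\D(X))+1$ whenever $\gamma'\in\mathcal O(s)$ and $s$ is a piece of $\gamma$. Consequently, if two curves $\beta_1,\beta_2$ have a pair of disjoint pieces, then
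\begin{equation}\label{pieces}
\dd(\beta_1,\beta_2)\le5\dd(\beta_1,\D(X))+5\dd(\beta_2,\D(X))+2.
\end{equation}

Fix a finite set $\mathcal B$ of simple closed geodesics that fills $S$. The curves of $k^{-1}\mathcal B$ are uniformly close to $\Phi(k)$. By \eqref{pieces}, to prove 2.\ it suffices to find $\beta_1\in k_1^{-1}\mathcal B$ and $\beta_2\in k_2^{-1}\mathcal B$ with disjoint pieces.

Only boundedly many lifts of curves of $\mathcal B$ meet a set of given diameter, and the number of lifts separating two points tends to infinity with their distance. The same holds for $k^{-1}\mathcal B$, uniformly for $\|k\|\le K$. So every connected set of large diameter meets such a lift. Also, two connected sets of bounded diameter that are far apart lie strictly on opposite sides of such a lift.

Fix a lift $\tilde X$. If $R$ is large, $\tilde X$ meets lifts of a single oriented curve $\beta_1\in k_1^{-1}\mathcal B$ at $12\gen-5$ points that are as far from each other as we wish. Near each of them, a lifted piece of $\beta_1$ starts on $\tilde X$, and its diameter is bounded in terms of $K$. These project to distinct pieces, because $\tilde X$ has trivial stabiliser. By (F1), two of them, $\tilde s_1$ and $\tilde s_2$, end on the same lift $\eta\tilde X$. Their loops bound a bigon in $S/X$ with embedded interior. In the universal cover of $S/X$, this bigon has sides $\tilde s_1,\tilde s_2$, and its vertices are the images of $\tilde X$ and $\eta\tilde X$.

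Some lift $\tilde\beta_2$ of a curve $\beta_2\in k_2^{-1}\mathcal B$ separates $\tilde s_1$ from $\tilde s_2$ in $\Hy$. Its components in the open bigon are arcs with both ends at vertices. Suppose that none of them joins the two vertices. Together with the vertices, they then form two disjoint compact sets, and (F2) gives a path from $\tilde s_1$ to $\tilde s_2$ avoiding $\tilde\beta_2$. This is impossible. So some piece of $\beta_2$ lies in the open bigon, and it is disjoint from the piece $s_1$ of $\beta_1$.
\end{proof}

From now on, $A=(g_n)$ and $(\Phi(g_n))$ are both $\lambda$-quasi-geodesics. Implicit constants depend only on $S$ and $\lambda$.

\begin{lemma}\label{acyl}
For every $K_0\ge1$ there is an integer $N=O(K_0)$ with the following property. For every $K$ there is $R$ such that, if $u,u'\in G$ satisfy
\[d(u,u')\le K,\qquad\dd(\Phi(u),\Phi(g_i))\le K_0,\qquad\dd(\Phi(u'),\Phi(g_{i+2N}))\le K_0,\]
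then $d(u,g_i)\le R$.
\end{lemma}

\begin{proof}
After a right translation and a shift of indices, $i=0$ and $g_0=\Id$. Let $R_0$ be given by Lemma~\ref{arc} for homeomorphisms of norm at most $2\lambda N+\lambda$.

Lift the curve $\Phi(u)$ to a path going once around it. If this path has diameter at most $R_0$, call it $\tilde X$. Otherwise let $\tilde X$ be a proper subpath of diameter exactly $R_0$. Let $X$ be the projection of $\tilde X$, which is either the curve $\Phi(u)$ or an arc in it. Define $\tilde X'$ and $X'$ in the same way from $\Phi(u')$.

\medskip
\emph{If $N$ is a large multiple of $K_0$, every curve meets $X\cup X'$.} Suppose that a curve $\delta$ misses this set. By hyperbolicity, $\Phi(g_N)$ is within $O(K_0)$ of a geodesic from $\Phi(u)$ to $\Phi(u')$. It is therefore within $O(K_0)$ of a geodesic from $\delta$ to one of these two curves, say $\Phi(u)$. The other case is symmetric, with $g_{2N}$ in place of $g_0$.

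The set $\D(X)$ contains $\delta$ and a parallel copy of $\Phi(u)$, and it is uniformly quasi-convex. (If $X$ is a curve, it has diameter at most $2$.) So both $\Phi(g_0)$ and $\Phi(g_N)$ are within $O(K_0)$ of $\D(X)$. We conclude that $\dd(\Phi(g_0),\Phi(g_N))=O(K_0)$, directly if $X$ is a curve and by Lemma~\ref{arc} if $X$ is an arc. This contradicts the choice of $N$.

\medskip
\emph{The homeomorphism $u$ is bounded.} In what follows, bounds depend on $S$, $R_0$ and $K$. Since no curve misses $X\cup X'$, the sets $X$ and $X'$ meet. Translate the lifts so that $Z_0=\tilde X\cup\tilde X'$ is connected and passes near $o$. Its diameter is at most $2R_0$. The diameter of $u(Z_0)$ is bounded too, because $u(\tilde X)$ and $u'(\tilde X')$ are segments of lifts of $\alpha$, no longer than $\alpha$, and $d(u,u')\le K$.

The set $\Gamma Z_0$ is connected. Otherwise, a small connected subsurface neighbourhood of $X\cup X'$ would have disconnected preimage. It would then either lie in a disc or have a non-contractible boundary curve, and in both cases some curve would miss $X\cup X'$.

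Hence $\Sigma_0=\{\eta\in\Gamma:\eta Z_0\cap Z_0\ne\emptyset\}$ generates $\Gamma$. There are only finitely many possibilities for $\Sigma_0$, so the elements of $\Sigma$ are words of bounded length in $\Sigma_0$. Fix $x\in Z_0$. Some path-connected union $Z$ of boundedly many translates of $Z_0$ contains $x$ and all $sx$, $s\in\Sigma$. Both $Z$ and $u(Z)$ have bounded diameter.

In particular each $s\in\Sigma$ moves $u(x)$ by a bounded amount. As $\Gamma$ is non-elementary, this forces $u(x)$ to be at bounded distance from $o$. So $u$ moves the points of $Z$, and hence those of $\Gamma Z$, by a bounded amount.

Finally let $y\in\Hy$. Any circle centred at $y$ can be followed at bounded distance by a loop in $\Gamma Z$. Taking a large but bounded radius, we get a loop that winds once around $y$ and stays at bounded distance from $y$. Its image under $u$ winds around $u(y)$, and also stays at bounded distance from $y$. Thus $d_\Hy(y,uy)$ is bounded.
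\end{proof}

\begin{proof}[Proof of $\textit{3.}\Rightarrow\textit{1.}$]
For $g\in G$, let $b(g)$ be an index $n$ such that $\Phi(g_n)$ is nearest to $\Phi(g)$. By hyperbolicity and \eqref{lip}, the function $b$ is coarsely Lipschitz, and $b(g_n)=n+O(1)$.

We claim that for every $K\ge2$ there are $N(K)=O(\log K)$ and $R(K)$ such that
\begin{equation}\label{slow}
d(g,g')\le K\ \text{ and }\ d(g,A)>R(K)\ \Longrightarrow\ |b(g)-b(g')|\le N(K).
\end{equation}
Let $d(g,g')\le K$. The image under $\Phi$ of the segment $[g,g']$ is a path with $O(K)$ bounded steps. So a geodesic from $\Phi(g)$ to $\Phi(g')$ lies within $O(\log K)$ of this image \cite[Proposition III.H.1.6]{BH}. That geodesic passes within $O(1)$ of $\Phi(g_n)$ for every $n$ between $b(g)$ and $b(g')$ that is not within $O(1)$ of either.

Take $K_0=O(\log K)$ accordingly, and let $N$ be given by Lemma~\ref{acyl}. If $|b(g)-b(g')|>2N+O(1)$, the lemma applies to two points $u,u'$ of $[g,g']$, with $K+C$ in place of $K$. It bounds $d(u,A)$, and hence $d(g,A)$, in terms of $K$. This proves \eqref{slow}.

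Now consider a $\mu$-quasi-geodesic with endpoints in $A$. Choose $K\ge2\mu$ so large that $4\lambda\mu^2N(K)\le K$, and put $R=R(K)$. Take a subpath that stays at distance more than $R$ from $A$ and whose ends are within $R+2\mu$ of $A$. Let $T$ be the length of its parameter interval.

Cut this interval into at most $2\mu T/K+1$ intervals of length at most $K/(2\mu)$. By \eqref{slow}, the values of $b$ at the two ends differ by at most $N(K)(2\mu T/K+1)$. As both ends are close to $A$,
\[\frac T\mu-\mu\le\lambda N(K)\Big(\frac{2\mu T}K+1\Big)+O(R+\mu)\le\frac T{2\mu}+\lambda N(K)+O(R+\mu).\]
So $T$ is bounded in terms of $S$, $\lambda$ and $\mu$. The same is then true of the distance from any point of the quasi-geodesic to $A$. Hence $A$ is Morse, which completes the proof of Theorem~\ref{main}.
\end{proof}

\section{Consequences for homeomorphisms and subgroups}\label{seccor}

\begin{proof}[Proof of Corollary~\ref{elements}]
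The homeomorphism $f$ acts hyperbolically exactly when $(\Phi(f^n))$ is a quasi-geodesic. By \eqref{lip}, $A=(f^n)$ is then a quasi-geodesic too. So the equivalences follow from Theorem~\ref{main}.

The sequence $\|f^n\|$ is subadditive, so $\|f^n\|\ge nv$ for $v=\lim\|f^n\|/n>0$. By Lemma~\ref{add}, the sequence $\|f^n\|-c$ is superadditive for some $c$, so $\|f^n\|\le nv+c$.

Fix $m\geq1$ with $\|f^m\|\ge B$. If $p\in A$ is nearest to $h$, then $pf^m$ is nearest to $hf^m$, and $d(p,pf^m)=\|f^m\|$. By \eqref{contr},
\[2\,d(h,A)\le d(h,hf^m)\le m\,d(h,hf)=m\,\|hfh^{-1}\|.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{groups}]
For 1., apply Theorem~\ref{main}, with its uniform constants, to all word geodesics of the subgroup. If the orbit map is a quasi-isometric embedding, \eqref{lip} ensures that these are uniform quasi-geodesics of $G$.

For 2., Theorem~\ref{main} shows that $\Phi$ sends the sequence to an $L$-local quasi-geodesic whose constants do not depend on $L$. In a hyperbolic space, such a sequence is a global quasi-geodesic once $L$ is large \cite[Chapter 3]{CDP}. By \eqref{lip}, the original sequence is a quasi-geodesic, and by Theorem~\ref{main} it is Morse.
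\end{proof}

\end{document}
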